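\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{rk}{Remark}
\newtheorem{prop}{Proposition}
\newtheorem{clly}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\D}{{\mathbb{D}}}
\DeclareMathOperator{\fil}{Fill}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Completely invariant domains of entire functions of finite order.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a transcendental entire function of finite order. It is proved that $f$ cannot have two disjoint completely invariant domains. Baker asserted this in 1970 for all transcendental entire functions, but his topological argument is now known to fail, even in order one. The same conclusion is obtained for the Fatou components of every iterate of $f$, so the Fatou set is empty, connected, or has infinitely many components. The main step is a logarithmic bound on the spiralling of one invariant domain around another.
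\end{abstract}
\maketitle

\section{Introduction.}

The subject of this paper is the number of completely invariant domains of an entire function $f$. A domain $U$ is {\em completely invariant} if $f^{-1}(U)=U$. The function has {\em finite order} if there is $\rho$ such that $\log|f(z)|\leq |z|^\rho$ for large $|z|$. See \cite{berg} for the basic facts on the Fatou set.

The function $\lambda e^z$, $0<\lambda<1/e$, has one completely invariant Fatou component, and the meromorphic function $\tan z$ has two. Baker \cite{baker} stated in 1970 that a transcendental entire function never has two disjoint completely invariant domains. In 2016 Duval found a gap in the proof. Rempe-Gillen and Sixsmith \cite{rs} then showed that no argument using only the connectedness of the preimages can work: for $e^z+z$ there are infinitely many disjoint simply connected domains, each with connected preimage. A repair was proposed in the preprint \cite{ds}, but the question is listed as open in \cite{rs} and in Eremenko's problem note \cite{er}.

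The closest earlier result is Theorem 1.3 of \cite{rs}. It gives Baker's conclusion for simply connected domains under additional hypotheses: for instance, when $f$ has finitely many singular values or an omitted value, when $\infty$ is accessible from one of the domains, or when the singular values in one of them are compactly contained in it. Here nothing is assumed about singular values or about the domains. Since $e^z+z$ has order one, the dynamics must be used.

\begin{thm}\label{t1}
A transcendental entire function of finite order does not have two disjoint completely invariant domains.
\end{thm}

The method comes from the work of Iglesias, Portela, Rovella and Xavier \cite{iprx} on annulus maps with a completely invariant continuum. They compute an index along a curve made of crosscuts, all of which contribute with the same sign. They do so in the universal covering, where the degree multiplies the displacement around the annulus. We use this scheme to count preimages instead of fixed points, and to show that a long spiral is mapped to a longer one. As the degree is now infinite, the errors made in closing up the curves have to be controlled, and this is done with potential theory.

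The theorem settles Baker's question in finite order only. No claim is made about a general function of infinite order.

Theorem \ref{t1} is deduced from a bound on spiralling, which is a dynamical counterpart of the spiral theorem of Ahlfors \cite{ahl}. It is stated for cycles of domains; the main case is $p=1$.

\begin{thm}\label{t2}
Let $f$ be a transcendental entire function of finite order. For $j\in\Z/p\Z$ let $U_j$ and $V_j$ be disjoint domains, and let $b_j\in V_j$. Assume that:
\begin{enumerate}
\item the $U_j$ are unbounded and simply connected, any two of them are equal or disjoint, and $f(U_j)\subset U_{j+1}$;
\item almost every point near $b_{j+1}$ has infinitely many preimages in $V_j$.
\end{enumerate}
Then every branch of $\arg(z-b_j)$ on $U_j$ is bounded by a constant times $\log(e+|z|)$.
\end{thm}

The winding of images of curves was used by Rippon and Stallard \cite{ripst} for a different problem on unbounded Fatou components. Allowing cycles in Theorem \ref{t2} gives a result on the iterates of $f$, which in general have infinite order.

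\begin{thm}\label{t3}
Let $f$ be a transcendental entire function of finite order. Then every iterate of $f$ has at most one completely invariant Fatou component. In particular, the Fatou set of $f$ is empty, connected, or has infinitely many components.
\end{thm}

Section 2 recalls the classical estimates that are needed. Section 3 introduces the index and the lemmas used to compute it. Theorem \ref{t2} is proved in Section 4 and Theorem \ref{t1} in Section 5. The last section contains Theorem \ref{t3} and one more application.

\section{Conformal invariants.}

Write $D_r=\{|z|<r\}$ and $\D=D_1$. The letter $C$ denotes absolute constants. If $K$ is compact, $\fil(K)$ is the union of $K$ and the bounded components of its complement. By the open mapping theorem, $f(\fil(K))\subset\fil(f(K))$ for every entire $f$.

Three classical results will be used. The first is Theorem IV.5.2 of \cite{gm}, the second follows from Theorems 3.2 and 1.9 of \cite{duren}, and the third is in Chapter XI of \cite{nev}.

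\medskip\noindent
{\bf Ahlfors--Beurling estimate.} {\em Let $\Omega$ be a simply connected domain, $I$ an arc of its boundary, and $\sigma$ an arc in $\Omega$ from a point $z$ to $\partial\Omega\setminus I$. Suppose that in some conformal metric $\Omega$ has area at most $A$, and every curve from $\sigma$ to $I$ has length at least $l$. Then the harmonic measure of $I$ at $z$ is at most $\frac8\pi\exp(-\pi l^2/A)$.}

\medskip\noindent
{\bf Maximal Theorem.} {\em If $\Psi$ is holomorphic in $\D$ and $\re\Psi\geq0$, then we have $\sup_{r<1}|\Psi(re^{it})|\leq C|\Psi(0)|$ for all $t\in[0,2\pi]$ outside a set of measure $\pi/2$.}

\medskip\noindent
{\bf Gross star Theorem.} {\em A germ of the inverse of an entire function can be continued analytically along almost every ray from its base point.}
\medskip

The universal covering of the annulus $\C\setminus\{0\}$ is $\zeta\mapsto e^\zeta$, with deck transformation $T(\zeta)=\zeta+2\pi i$. The {\em height} of $\zeta$ is $\im\zeta$. A subset of the covering plane is {\em free} if it is disjoint from its images under $T^k$, $k\neq0$.

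\begin{lemma}\label{koebe}
If $U$ is simply connected and $b\notin U$, then every branch of $\log(z-b)$ is $2\pi$-Lipschitz for the hyperbolic metric of $U$.
\end{lemma}

\begin{proof}
The image of $U$ is free, so it contains no disc of radius greater than $\pi$. By Koebe's theorem its hyperbolic density is at least $1/2\pi$.
\end{proof}

A {\em crosscut} of a vertical line is an arc that meets the line exactly at its endpoints. Its {\em base} is the segment between the endpoints. Its {\em shadow} is the closed disc bounded by the arc and the base.

\begin{lemma}\label{shadow}
The base of a free crosscut has length less than $2\pi$, and its shadow is free.
\end{lemma}

\begin{proof}
Otherwise the endpoints of the crosscut and of its translate would interlace or have a point in common, and the two arcs would meet. So the boundaries of the translates of the shadow are disjoint Jordan curves. None of them lies inside another, since they enclose equal areas.
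\end{proof}

\section{The index.}

Let $g$ be a nonconstant entire function. Fix a smooth convex function $\chi$ with $\chi(t)=0$ for $t\leq-2$ and $\chi(t)=t+1$ for $t\geq0$. Define
$$
u=\chi(\log|g|),\qquad \eta=u_x\,dy-u_y\,dx,\qquad \nu=\frac1{2\pi}\Delta u\,dx\,dy .
$$
The function $u$ is smooth and subharmonic, and $0\leq u\leq 1+\log^+|g|$. Where $|g|\geq1$ we have $u=1+\log|g|$ and $\eta=d\arg g$.

The number $\nu(G)$ is the average number of solutions of $g(z)=y$ in $G$, where $y$ is distributed in $\D$ with a smooth radial density. Likewise $\frac1{2\pi}\int_\gamma\eta$ is the average index of $g\circ\gamma$ about $y$. Green's formula gives the argument principle in the form
\begin{equation}\label{green}
\int_{\partial G}\eta=2\pi\nu(G).
\end{equation}
The pullbacks of $u$, $\eta$ and $\nu$ to the covering plane are denoted by the same letters.

\begin{lemma}\label{radius}
Let $S$ be a bounded Jordan domain, $\phi:\D\to S$ a conformal map, and $h$ the harmonic function in $S$ with boundary values $u$. Let $\Psi$ be holomorphic, with $\re\Psi=h\circ\phi$ and $\Psi(0)$ real. If $\sigma$ is a segment of a radius of $\D$, then
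$$
\sup_{\phi(\sigma)}u\leq\sup_\sigma|\Psi|\qquad\text{and}\qquad
\Big|\int_{\phi(\sigma)}\eta\Big|\leq2\sup_\sigma|\Psi|+2\pi\nu(S).
$$
\end{lemma}

\begin{proof}
The first inequality holds because $u\leq h$. By the Riesz decomposition,
$$
u(\phi(z))=\re\Psi(z)+\int\log\Big|\frac{z-a}{1-\bar az}\Big|\,d(\phi^*\nu)(a).
$$
Along a segment, each of $\arg(z-a)$ and $\arg(1-\bar az)$ varies by at most $\pi$. This gives the second inequality.
\end{proof}

Let $X$ be a piecewise analytic arc in the covering plane from $\zeta_0$ to $\zeta_1$, with $\im\zeta_0<\im\zeta_1$. Suppose that the horizontal half-lines going to the left from $\zeta_0$ and $\zeta_1$ meet $X$ only at these points. Together with $X$ they bound a domain $G(X)$, which contains the far left part of the strip between them.

\begin{lemma}\label{index}
If $|e^{\zeta_0}|,|e^{\zeta_1}|\leq r$, then
$$
\Big|\int_X\eta-2\pi\nu(G(X))\Big|\leq C\sup_{D_{3r}}u .
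$$
\end{lemma}

\begin{proof}
Since $\eta$ is smooth at the origin of the $z$-plane, (\ref{green}) applies to $G(X)$. It remains to bound the integral of $\eta$ along a segment $[0,z]$ with $|z|\leq r$. Apply Lemma \ref{radius} to $S=D_{2r}$. On the segment $|\Psi|\leq3h(0)$, and Jensen's formula gives $\nu(D_{2r})\leq C\sup_{D_{3r}}u$.
\end{proof}

The next lemma provides a better way of closing a curve inside a long shadow.

\begin{lemma}\label{link}
Let $L\geq4$ and $x\leq2L$. Let $N$ be the shadow of a free crosscut of $\{\re\zeta=x\}$, lying to the right of this line, and let $S\subset N$ be a Jordan domain with piecewise analytic boundary. Suppose that $S$ contains an arc $E\subset\{\re\zeta\geq3L\}$ that joins $\{\re\zeta=3L\}$ to $\{\re\zeta=4L\}$, and that $u\leq9L$ on $E$. Put $m=\nu(S)$ and $\Lambda=L+m/L$.

Then there is an analytic arc $\sigma$ from $E$ to $\partial S\cap\{\re\zeta>x\}$, contained in $S$ except for its last point, such that
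$$
\sup_\sigma u\leq C\Lambda\qquad\text{and}\qquad\Big|\int_{\sigma'}\eta\Big|\leq C\Lambda+2\pi m\quad\text{for every subarc $\sigma'$ of $\sigma$}.
$$
\end{lemma}

\begin{proof}
Let $\varphi\leq1$ be the Green equilibrium potential of $E$ in $S$, and let $\mu$ be its measure. The Dirichlet integral of $\varphi$ is $2\pi\mu(E)$. As $S$ is free, each vertical line between $3L$ and $4L$ contains a segment of length at most $2\pi$ from $E$ to $\partial S$. Hence $2\pi\mu(E)\geq L/2\pi$.

Take $h$ as in Lemma \ref{radius}. Then $h-u$ is the Green potential of $\nu$, so
$$
\int(h-u)\,d\mu=\int\varphi\,d\nu\leq m.
$$
Thus some $\zeta_*\in E$ satisfies $h(\zeta_*)\leq9L+4\pi^2m/L$.

The harmonic measure of $\partial S\cap\{\re\zeta=x\}$ at $\zeta_*$ is at most that of the base of $N$ in $N$. Apply the Ahlfors--Beurling estimate with a vertical segment from $\zeta_*$ to $\partial N$ and the Euclidean metric on $N\cap\{\re\zeta<\re\zeta_*\}$. Here $l=\re\zeta_*-x\geq L$ and $A=2\pi l$, so this harmonic measure is at most $\frac8\pi e^{-L/2}<\frac12$.

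Choose $\phi$ with $\phi(0)=\zeta_*$. By the Maximal Theorem there is a radius on which $|\Psi|\leq Ch(\zeta_*)$ and whose image ends at a smooth point of $\partial S\cap\{\re\zeta>x\}$. Lemma \ref{radius} finishes the proof.
\end{proof}

\section{Proof of Theorem 2.}

Put $\langle z\rangle=\log(e+|z|)$. If $\theta$ is a branch of the argument on a domain and $K$ is a compact subset of that domain, define
$$
Q_\theta(K)=\max_{z\in K}\frac{|\theta(z)|}{\langle z\rangle}.
$$
The theorem follows from the fact that this quantity, once it is large, is doubled by the map.

\begin{prop}\label{double}
Let $g$ be a transcendental entire function of finite order. Let $U$ and $U'$ be simply connected domains with $0\notin U$ and $g(U)\subset U'\subset\{|z|>1\}$. Fix branches $\theta$ and $\theta'$ of the argument on them, and a point $z_0\in U$. Assume that:
\begin{enumerate}
\item[(H1)] there is a domain $V\ni0$, disjoint from $U$, with $\nu(V)=\infty$;
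\item[(H2)] for every large $R$, a fixed compact set is joined to $\{|z|=R\}$ by an analytic arc on which $|g|\leq R^2$, and which is either contained in $U$ or disjoint from $U$.
\end{enumerate}
Then there is $Q_0>0$ such that every analytic arc $\gamma\subset U$ starting at $z_0$ with $Q_\theta(\gamma)\geq Q_0$ satisfies $Q_{\theta'}(g(\gamma))\geq2Q_\theta(\gamma)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t2}, assuming Proposition \ref{double}]
Conjugating by a dilation, we may assume that the closed unit disc about each $b_j$ lies in $V_j$ and in the neighborhood given by (2). Put $g_j(z)=f(z+b_j)-b_{j+1}$. This function maps $U_j-b_j$ into $U_{j+1}-b_{j+1}$, and it satisfies (H1) with $V=V_j-b_j$.

Choose $z_j\in U_j$, and let $K_j(t)$ be the closed hyperbolic disc in $U_j$ with center $z_j$ and radius $t$. By the Schwarz lemma there is $c\geq0$ with
$$
f(K_j(t))\subset K_{j+1}(t+c)\qquad\text{for all $j$ and $t$}.
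$$
Let $R(t)$ be the largest modulus of a point of $\bigcup_jK_j(t)$. It is continuous and tends to infinity, and $R(t+c)/R(t)$ is bounded for large $t$ by Lemma \ref{koebe}. Given a large $R$, choose $t$ with $R(t)=2R$. Some $K_l(t)$ contains a geodesic from $z_l$ to a point of modulus $2R$, and $|f|=O(R)$ on it. Since $U_l$ is equal to $U_j$ or disjoint from it, (H2) holds for every $g_j$.

Fix branches $\theta_j$ of the argument on $U_j-b_j$, and put $q_j(t)=Q_{\theta_j}(K_j(t)-b_j)$. Take one $Q_0$ that works for all the $g_j$. Apply the proposition to the geodesic from $z_j$ to a point where the maximum is attained. It shows that $q_j(t)\geq Q_0$ implies $q_{j+1}(t+c)\geq2q_j(t)$, and hence $q_{j+n}(t+nc)\geq2^nQ_0$ for all $n$. But $q_{j+n}(t+nc)$ grows at most linearly in $n$, by Lemma \ref{koebe}. So $q_j(t)<Q_0$ for all $j$ and $t$.
\end{proof}

The rest of this section is the proof of Proposition \ref{double}. Fix $\rho\geq1$ such that $u\leq r^\rho$ on $\overline{D_r}$ for all large $r$. Constants $C_1,C_2,C_3$ depend only on $\rho$.

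\subsection{Lifting the arc.}

Put $Q=Q_\theta(\gamma)$ and assume that the conclusion fails for $\gamma$. Since $|g|>1$ on $U$, this gives
\begin{equation}\label{bound}
|\theta'(g(z))|\leq2Q\langle g(z)\rangle\leq2Q(u(z)+1)\qquad\text{for all } z\in\gamma .
\end{equation}
The integral of $\eta$ along a subarc of $\gamma$ is the increment of $\theta'\circ g$. So (\ref{bound}) bounds it in terms of the values of $u$ at the two endpoints.

Shorten $\gamma$ so that it ends at a point $z_1$ where $|\theta|/\langle z\rangle$ equals $Q$. After a complex conjugation we may assume that $\theta(z_1)>0$. Put
$$
s=|z_1|,\qquad H=\theta(z_1)=Q\langle s\rangle .
$$
Let $\tilde\gamma$ be the lift of $\gamma$ given by $\log|z|+i\theta(z)$, and let $\zeta_1$ be its last point. This arc is free. Points of $\gamma$ of modulus less than $s$ have $\theta<H$. Therefore the half-line to the left of $\zeta_1$ meets $\tilde\gamma$ only at $\zeta_1$, and it does not meet $T^{-k}\tilde\gamma$ for $k\geq1$.

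We will show below that there are constants $s_1\geq|z_0|$ and $Q_1$, independent of $\gamma$, such that $s>s_1$ and $Q\geq Q_1$ cannot both hold. We first deal with the case $s\leq s_1$, for any given $s_1\geq|z_0|$.

Let $u_1$ be the supremum of $u$ on $D_{3s_1}$, and put $m_*=4u_1+5$. By (H1) there is a compact set $E\subset V$ with $\nu(E)\geq m_*$. There is a constant $c_E$ such that every point of $E\setminus\{0\}$ is joined to $0$ by a path in $V$ that ends radially and along which the argument varies by at most $c_E$.

For large $Q$ we have $H>\theta(z_0)$. Let $\zeta_0$ be the leftmost point of $\tilde\gamma$ at height $\theta(z_0)$, and let $X$ be the subarc from $\zeta_0$ to $\zeta_1$. Consider a lift of a point of $E$ whose height lies in $(\theta(z_0)+c_E,H-c_E)$. It belongs to $G(X)$, because the lifted path misses $X$ and stays between the two half-lines. Hence
$$
2\pi\nu(G(X))\geq m_*\big(H-\theta(z_0)-2c_E-2\pi\big).
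$$
By Lemma \ref{index} and (\ref{bound}), the left side is at most $4Q(u_1+1)+Cu_1$. As $H\geq Q$, this is impossible when $Q$ is large.

\subsection{Constructions in a large annulus.}

From now on $s$ and $Q$ are large, in a sense that does not depend on $\gamma$. Put $L=\log s$. Let $\zeta_0$ now be a point of $\tilde\gamma$ with least real part, and let $X$ be the subarc from $\zeta_0$ to $\zeta_1$.

Points of $X$ with real part at most $L/2$, among them $\zeta_0$, have height at most $Q\langle\sqrt s\rangle\leq H-QL/3$. So $G=G(X)$ is defined, and it contains the half-strip
$$
\Sigma=\{\re\zeta\leq L/2,\ H-QL/3<\im\zeta<H\}.
$$
Moreover,
\begin{equation}\label{outside}
T^{-k}X\cap\overline G=\emptyset\qquad\text{for } k\geq1 .
\end{equation}
Indeed, $T^{-k}X$ misses $X$ and both half-lines. It contains $T^{-k}\zeta_0$, and the half-line to the left of this point misses $\partial G$ and runs below the strip.

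Apply (H2) with $R=s^4$, and take a subarc $\tau$ that crosses the annulus $\{\sqrt s<|z|<s^4\}$, meeting its boundary only at the two endpoints. On $\tau$ we have $u\leq9L$. Let $\tau_k=T^k\tau_0$, $k\in\Z$, be its lifts. At most one of them meets $X$, since either $\tau\subset U$ or $\tau\cap U=\emptyset$. Call that one {\em exceptional}.

\begin{lemma}\label{straight}
The heights of the points of $\tau_k$ differ by at most $C_1L$. Furthermore, there is $x\in(L,2L)$ such that the line $\{\re\zeta=x\}$ meets $X$ transversally in a finite set, and meets each $\tau_k$ in a set of diameter at most $C_2$.
\end{lemma}

\begin{proof}
As $g$ is transcendental, there is a point $w$ with $|w|=\sqrt s$ and $u(w)\geq9L+1$. In the slit disc $D_{s^4}\setminus\tau$ we have $u\leq9L$ on the slit and $u\leq s^{4\rho}$ on the circle. So the circle has harmonic measure at least $s^{-4\rho}$ at $w$.

Apply the Ahlfors--Beurling estimate, with an arc of $\{|z|=\sqrt s\}$ from $w$ to $\tau$, and with the metric $|dz|/|z|$ on the annulus, whose area is $7\pi L$. It follows that the annulus is crossed by an arc $\kappa$, disjoint from $\tau$, of length at most $C\sqrt\rho\,L$. We may assume that its lifts are polygonal.

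The arc $\tau_k$ lies in the region between two consecutive lifts $\kappa'$ and $T\kappa'$. This region is free, so every point of $\tau_k$ is within vertical distance $2\pi$ of $\kappa'\cup T\kappa'$. This proves the first assertion.

The number of points of $\kappa'$ on $\{\re\zeta=x\}$, integrated over $x$, is at most the length of $\kappa'$. So this number is at most $2C\sqrt\rho$ for a set of $x\in(L,2L)$ of positive measure. Choose $x$ in this set so that the line is transverse to $X$. By Lemma \ref{shadow}, intersection points that are consecutive along $\kappa'$ are less than $2\pi$ apart. This gives the second assertion.
\end{proof}

Call an index $k$ {\em good} if $\tau_k$ is not exceptional and all its heights lie in $(H-QL/3,H)$. Such a $\tau_k$ starts in $\Sigma$ and misses $\partial G$, so it is contained in $G$. Since $1/6\pi>1/20$ and $Q$ is large, there are at least $QL/41$ consecutive good indices.

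For good $k$, let $S_k$ be the component of $G\cap\{\re\zeta>x\}$ that contains the last point of $\tau_k$. The boundary of $G$ meets this half-plane in finitely many free crosscuts, which are subarcs of $X$. So $S_k$ is a Jordan domain contained in the shadow $N_k$ of one of them, and $\tau_k$ meets the base of $N_k$. As $N_k$ is free, the domains $S_k$ are distinct, hence disjoint. Put $m_k=\nu(S_k)$.

\begin{lemma}\label{nested}
Let $k$ and $k+1$ be good.
\begin{enumerate}
\item $TS_k\subset S_{k+1}$, and so $m_k\leq m_{k+1}$.
\item If $j\in\Z$ and $\tau_j$ meets $\overline{S_k}$, then $|j-k|\leq C_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{outside}), $TS_k$ misses $X$. It is a connected subset of $\{\re\zeta>x\}$ containing the last point of $\tau_{k+1}$, so it lies in $S_{k+1}$.

If $\tau_j$ is not exceptional, it can enter $N_k$ only through the base. This segment has length less than $2\pi$ and also meets $\tau_k$. So $2\pi|j-k|\leq C_2+2\pi$, by Lemma \ref{straight}. If $\tau_j$ is exceptional, then $\tau_{j+1}$ is not, and it meets $\overline{S_{k+1}}$ by the first part. The same argument applies to this pair.
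\end{proof}

Take $C_3$ to be an integer. Renumber the lifts so that all indices from $-C_3-1$ to $M+C_3+1$ are good, where $M\geq QL/50$.

\subsection{Growth of the index.}

Put $n=\nu(D_{\sqrt s})$ and $\delta=1/L+1/Q$. By (H1), $n\to\infty$ as $s\to\infty$.

\begin{lemma}\label{key}
There is an absolute constant $C_0$ such that
$$
K(n+m_{k-K})\leq C_0\,Q\,(L+\delta m_k)
$$
for all integers $K$ and $k$ with $Q\leq K\leq k\leq M$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{link} to $S_k$, taking for $E$ the part of $\tau_k$ after its last point on $\{\re\zeta=3L\}$. It gives an arc $\sigma\subset\overline{S_k}$ from $\tau_k$ to a point of $X$. Put $\Lambda=L+m_k/L$.

Define a simple arc $\Gamma$ in the $z$-plane as follows. Go radially from $0$ to the first point of $\tau$. Follow $\tau$ until it first meets $\exp(\sigma)$. Then follow $\exp(\sigma)$ to its end. Let $\Gamma_j$ be the lift of $\Gamma$ that contains the first point of $\tau_j$. It consists of a horizontal half-line, a piece of $\tau_j$, and a {\em last part}, which is a translate of a subarc of $\sigma$. Let $k'$ be the index for which the last part lies in $\sigma$ itself. By Lemma \ref{nested}, $|k'-k|\leq C_3$.

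Put $j=k-K$. For both $\Gamma_j$ and $\Gamma_{k'}$, the first two parts lie in $G$, and the last part lies in $\{\re\zeta>x\}$. The arc $\Gamma_{k'}$ ends on $X$, and $\Gamma_j$ ends outside $\overline G$ by (\ref{outside}). So each of them has a first point on $X$, and this point belongs to its last part. Cut the two arcs at these points. They are disjoint, and together with a subarc $X'$ of $X$ they bound a domain $G'\subset G$.

Apply (\ref{green}) to $G'$. Since $\eta$ is invariant under $T$, the integrals along the two cut arcs cancel, except for the integral along a subarc of $\sigma$. At both ends of $X'$ we have $u\leq C\Lambda$. Hence, by (\ref{bound}) and Lemma \ref{link},
\begin{equation}\label{upper}
2\pi\nu(G')\leq4Q(C\Lambda+1)+C\Lambda+2\pi m_k\leq CQ(L+\delta m_k).
\end{equation}

It remains to bound $\nu(G')$ from below. The part of $\Sigma$ between the two half-lines contributes $(k'-j)n\geq Kn/2$. We claim that $S_l\subset G'$ whenever $j+2C_3<l<k-2C_3$. The connected set $\tau_l\cup S_l$ lies in $G$ and meets $G'$, so it is enough to see that it misses the two cut arcs.

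It misses $\tau_j$ and $\tau_{k'}$, by Lemma \ref{nested}. The last parts lie in $\overline{S_k}$ and $T^{j-k'}\overline{S_k}$, so the same lemma shows that $\tau_l$ misses them. Finally, each cut last part, apart from its endpoint on $X$, is a connected subset of $G\cap\{\re\zeta>x\}$ that starts on $\tau_j$ or $\tau_{k'}$. If it met $S_l$, then $S_l$ would contain that starting point, which has just been excluded. This proves the claim.

As $K\geq Q$ is large, there are at least $K/2$ such indices $l$, and $m_l\geq m_j$ for each of them. So $\nu(G')\geq K(n+m_j)/2$, and the lemma follows from (\ref{upper}).
\end{proof}

Take $s$ and $Q$ so large that $L\geq100$, $n\geq200C_0$ and $2C_0\delta\leq e^{-200(\rho+1)}$.

First use Lemma \ref{key} with $K=k=k_0:=\lceil M/2\rceil$. Since $k_0\geq QL/100$, it gives $2L\leq L+\delta m_{k_0}$. Therefore $\delta m_k\geq L$ for all $k$ with $k_0\leq k\leq M$.

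Next use it with $K=\lceil Q\rceil$. For $k_0\leq k\leq M-K$ it gives
$$
m_k\leq C_0(L+\delta m_{k+K})\leq2C_0\delta\,m_{k+K}\leq e^{-200(\rho+1)}m_{k+K}.
$$
We have $m_{k_0}\geq1$ and $(M-k_0)/K\geq L/200+2$. So this inequality can be applied $\lceil L/200\rceil$ times, leaving at least $K$ further indices. For each of these, $m_k\geq s^{\rho+1}$. Hence
$$
\nu(G)\geq Qs^{\rho+1}.
$$

On the other hand, both ends of $X$ project into $\overline{D_s}$. So Lemma \ref{index} and (\ref{bound}) give
$$
2\pi\nu(G)\leq4Q(s^\rho+1)+C(3s)^\rho .
$$
The two estimates contradict each other for large $s$. This provides the constants $s_1$ and $Q_1$, and finishes the proof of Proposition \ref{double}.\qed

\begin{rk}
The finiteness of the order was used twice: in Lemma \ref{straight} and in the last estimate.
\end{rk}

\section{Completely invariant domains.}

We now show that connected preimages force more spiralling than Theorem \ref{t2} allows. The next proposition is what survives of Baker's argument, and the closed chain of lifts in its proof is his. The wrapping that it describes is the mechanism behind the examples of \cite{rs}.

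\begin{prop}\label{wrap}
Let $f$ be a nonconstant entire function, and let $U$ and $V$ be disjoint unbounded domains. Assume that $f^{-1}(U)$ is connected, and that $f$ is not injective on some component of $f^{-1}(V)$. Then there is a disc $D$ such that every compact subset of $V$ is surrounded by a Jordan curve formed by a piecewise analytic arc in $U$ and a segment in $D$.
\end{prop}

\begin{proof}
Choose a path $\alpha$ in $f^{-1}(V)$ joining two distinct noncritical points with the same image $b$. Fix $a\in U$, and let $D$ be the disc with center $a$ and radius $2|a-b|$.

Given a compact set $E\subset V$, take a closed topological disc $B$, bounded by a smooth curve in $V$, whose interior contains $E\cup f(\alpha)$. As $U$ is connected and unbounded, $B\cap U=\emptyset$. The segment from $a$ to a nearest point of $B$ is orthogonal to $\partial B$. Prolong it slightly into $B$, and join its end to $b$ by a polygonal path in the interior of $B$.

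Traverse this path from $b$ to $a$, and move its vertices other than $b$ slightly, one after another. By the Gross star Theorem we can arrange that the two inverse branches at $b$ given by the ends of $\alpha$ both continue along the whole path. The new path consists of a part in $B$ ending at a point $b'\in\partial B$, followed by a segment $\beta\subset D$ that meets $B$ only at $b'$ and ends in $U$.

The two lifts end in $f^{-1}(U)$. Join their ends by a polygonal path $\alpha'$ in $f^{-1}(U)$ such that $f(\alpha')\cap\beta$ is finite. Put $A=f(\alpha')\cup\beta$, so that $A\cap B=\{b'\}$.

\medskip\noindent
{\bf Claim.} The set $A$ separates $b$ from $\infty$.

Suppose it does not. Then $\fil(A)\cap B=\{b'\}$. Let $\tilde A$ be the filled union of $\alpha'$ and the two lifts of $\beta$. Let $\tilde B$ be the filled union of $\alpha$ and the two lifts of the first part of the path. These continua are mapped into $\fil(A)$ and $B$ respectively. So $\tilde A\cap\tilde B$ is a finite subset of $f^{-1}(b')$, and it has at least two points.

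By Janiszewski's theorems \cite[\S61]{kur}, the complement of $\tilde A\cup\tilde B$ has a bounded component $W$, while $\fil(A)\cup B$ does not separate the plane. Hence $f(W)\subset\fil(A)\cup B$. The connected set $f(W)\setminus\{b'\}$ lies in one of the two pieces, say $\fil(A)$; the other case is symmetric. Then $\partial W\cap\tilde B$ is finite. As $\partial W$ has no isolated points, $\partial W\subset\tilde A$. Since $\tilde A$ is filled, this gives $W\subset\tilde A$, a contradiction. The claim is proved.
\medskip

The function $\arg(z-b)$ has a continuous branch on $\beta$. It also has one on $U$, because $V$ is connected and unbounded. By the claim it has none on $A$. So the difference of the two branches takes distinct values at two points of $f(\alpha')\cap\beta$ that are consecutive along $f(\alpha')$.

Take an arc joining these points within the corresponding part of $f(\alpha')$, and close it with a subsegment of $\beta$. The result is a Jordan curve that misses $B$ and has nonzero index about $b$. It therefore surrounds $B$.
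\end{proof}

For a domain $U$, let $\hat U$ be the union of $U$ and the interiors of all Jordan curves in $U$. This is a simply connected domain, and $f(U)\subset U'$ implies $f(\hat U)\subset\hat U'$.

\begin{prop}\label{cycle}
Let $f$ be a transcendental entire function of finite order. There are no domains $U_j$, $V_j$, $j\in\Z/p\Z$, with $U_j\cap V_j=\emptyset$ and the following properties:
\begin{enumerate}
\item $f^{-1}(U_{j+1})=U_j$, and any two of the $\hat U_j$ are equal or disjoint;
\item $f(V_j)\subset V_{j+1}$, and almost every point of $V_{j+1}$ has infinitely many preimages in $V_j$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that such domains exist. The $V_j$ are unbounded by (2), and the $U_j$ are unbounded by Picard's theorem. In particular $\hat U_j\cap V_j=\emptyset$. Choose $b_j\in V_j$. Theorem \ref{t2} applies to the $\hat U_j$, so a branch $\theta$ of $\arg(z-b_2)$ on $U_2$ is bounded on bounded sets.

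Choose $\varepsilon>0$ such that the closed disc of radius $\varepsilon$ about $b_2$ lies in $V_2$. Let $\eta$ and $\nu$ be the form and the measure associated with $g=(f-b_2)/\varepsilon$. Then $\eta=d(\theta\circ f)$ on $U_1$, and $\nu(V_1)=\infty$.

Apply Proposition \ref{wrap} to $U_1$ and $V_1$. It gives Jordan curves enclosing arbitrarily large $\nu$-measure, each formed by an arc in $U_1$ and a segment in a fixed disc $D$. The integrals of $\eta$ along the segments are uniformly bounded. So, by (\ref{green}), the increments of $\theta\circ f$ along the arcs are unbounded. But the ends of the arcs are mapped into the bounded set $f(D)$, a contradiction.
\end{proof}

\noindent
{\bf Theorem \ref{t1}.} {\em A transcendental entire function of finite order does not have two disjoint completely invariant domains.}

\begin{proof}
By Picard's theorem, two such domains would satisfy the conditions of Proposition \ref{cycle} with $p=1$.
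\end{proof}

\section{Applications.}

The first application concerns the iterates of $f$.

\medskip\noindent
{\bf Theorem \ref{t3}.} {\em Let $f$ be a transcendental entire function of finite order. Then every iterate of $f$ has at most one completely invariant Fatou component. In particular, the Fatou set of $f$ is empty, connected, or has infinitely many components.}

\begin{proof}
Let $U$ and $V$ be distinct Fatou components, both completely invariant under $f^p$. For $0\leq j\leq p$ put $U_j=f^{-(p-j)}(U)$ and $V_j=f^{-(p-j)}(V)$. Then $U_0=U_p=U$ and $V_0=V_p=V$.

The set $U_j$ is a union of Fatou components, and it differs from the connected set $f^j(U)$ by at most one point. So it is a Fatou component, and the same holds for $V_j$. Both are unbounded. The domain $\hat U_j$ is forward invariant under $f^p$ and misses $V_j$, so $\hat U_j=U_j$ by Montel's theorem. These domains contradict Proposition \ref{cycle}.

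If the Fatou set has finitely many components, then $f$ induces a surjective map of the set of components, hence a permutation. So all of them are completely invariant under some iterate, and there is at most one.
\end{proof}

The second application restricts the other invariant components when a completely invariant one is present.

\begin{clly}
Let $f$ be a transcendental entire function of finite order with a completely invariant Fatou component $U$. If $V\neq U$ is a Fatou component with $f(V)\subset V$, then $f:V\to V$ is a proper map of finite degree. In particular, $f$ has no finite asymptotic value in $V$ along a curve contained in $V$.
\end{clly}

\begin{proof}
By Theorem 1 of \cite{bolsch}, either $f:V\to V$ is proper of finite degree, or every point of $V$, with at most two exceptions, has infinitely many preimages in $V$. The second possibility is excluded by Proposition \ref{cycle} with $p=1$.
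\end{proof}

\end{document}
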